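\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fol}{\mathscr{F}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Ah}{\widehat{A}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\ind}{index}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ph}{ph}
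\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\scal}{scal}

\title{Torus actions and the mod 2 index of the Dirac operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy

\begin{abstract}
We prove that the $\alpha$-invariant of a closed connected spin manifold with an effective action of a $k$-dimensional torus is divisible by $\eta^k$. It follows that a homotopy sphere of dimension $8j+k$, $k=1,2$, that does not bound a spin manifold has degree of symmetry at most $k$, and we show that this bound is attained in every such dimension. It also follows that a closed simply connected manifold of dimension at least $5$ with an effective action of a $3$-torus admits positive scalar curvature. The divisibility theorem extends to the Rosenberg index and to the basic index of a taut Riemannian foliation.
\end{abstract}

\maketitle
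\tableofcontents

\section{Introduction}
Let $M$ be a closed connected spin manifold of dimension $n$. The Clifford-linear Dirac operator of $M$ has an index
\[ \alpha(M)\in KO_n, \]
where $KO_n$ is $\bZ$ for $n\equiv 0\bmod 4$, is $\bZ_2$ for $n\equiv 1,2 \bmod 8$, and is zero otherwise. In the first case $\alpha(M)$ carries the same information as the $\Ah$-genus. In the second case it detects exotic smooth structures: for $j\ge 1$ and $k=1,2$, half of the homotopy spheres of dimension $8j+k$ have $\alpha\ne 0$ \cite{Hitchin,LM}. These are the homotopy spheres that do not bound spin manifolds, often called \emph{Hitchin spheres}.

The \emph{degree of symmetry} $N(M)$ is the largest dimension of a compact Lie group acting smoothly and effectively on $M$. The Atiyah--Hirzebruch theorem \cite{AH} states that
\[ \Ah(M)\ne 0 \quad \Longrightarrow \quad N(M)=0. \]
For the mod 2 index the situation is more delicate. Lawson and Yau \cite{LY} proved that if $\alpha(M)\ne 0$, then a compact connected group acting effectively on $M$ is a torus. Tori cannot be excluded, since circles do act on some Hitchin spheres (cf. \cite{Bredon,SchultzCircle,Joseph}). This leaves the problem of determining how large the torus can be. For a homotopy sphere its dimension is at most $(n+1)/2$, and Schultz \cite{SchultzToral} obtained further upper bounds for certain homotopy spheres. For general $M$, vanishing of $\alpha(M)$ is known under conditions on the action, for example for circle actions that do not lift to the spin structure \cite{Ono}, or that have a fixed component of codimension two \cite{Wiemeler}. To our knowledge the optimal bound was not known even for spheres, and no bound independent of $n$ was known for general spin manifolds.

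In this article we determine the optimal bound. Let $\eta$ be the generator of $KO_1$, and recall that $\eta^2\ne 0$ and $2\eta=\eta^3=0$. Our main result is as follows.

\begin{theorem}\label{t:intro}
Let $M$ be a closed connected spin manifold of dimension $n$.
\begin{enumerate}
\item If a torus of dimension $k$ acts effectively on $M$, then $\alpha(M)\in \eta^k\cdot KO_{n-k}$.
\item If $n=8j+k$ with $k\in\{1,2\}$ and $\alpha(M)\ne 0$, then $N(M)\le k$.
\item For every $j\ge 1$ and $k\in\{1,2\}$ there is a homotopy sphere $\Sigma$ of dimension $8j+k$ with $\alpha(\Sigma)\ne 0$ and $N(\Sigma)=k$.
\end{enumerate}
\end{theorem}

Nothing is assumed about the isotropy groups or the fixed point set. Since $\eta$ is torsion, the case $k=1$ of (1) contains the Atiyah--Hirzebruch theorem. The existence of the circle actions in (3) for $k=1$ is due to Schultz \cite{SchultzCircle}; our construction treats $k=1,2$ together. Combining (2) with the work of Gromov--Lawson and Stolz gives the following.

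\begin{corollary}\label{c:intro}
A closed simply connected manifold $M$ of dimension at least $5$ with $N(M)\ge 3$ admits a metric of positive scalar curvature. The number $3$ cannot be lowered.
\end{corollary}

Part (1) of Theorem \ref{t:intro} is a special case of Theorem \ref{t:main}, which also covers two other indices. One is the Rosenberg index in $KO_n(C^*\pi_1M)$. There we obtain an integral counterpart of the vanishing theorem of Browder and Hsiang \cite{BH} for higher $\Ah$-genera (cf. also \cite{HochsMathai}). The other is the basic index of a Riemannian foliation, where we obtain a mod 2 refinement of a vanishing theorem of Gorokhovsky and Lott \cite{GL}.

Our approach is modelled on the work of Lin, Loizides, Sjamaar and Song \cite{LLSS}, which builds on \cite{AtiyahTrans,Paradan}. They study the isotypical components of a transverse Dirac operator by deforming it with the vector field of a taming map. The Lie algebra is not required to generate a closed group, because Molino's theory supplies the necessary compactness. For the constant taming map $\beta\in\ft$ the deformed operator is
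\[ D_\beta=D+\ii\, c(a(\beta)), \]
where $a(\beta)$ is the vector field generated by $\beta$. Witten \cite{Witten} used this operator, with one fixed $\beta$, to reprove the Atiyah--Hirzebruch theorem. A single $\beta$ cannot see the mod 2 index, because complex conjugation turns $D_\beta$ into $D_{-\beta}$. We therefore use all $\beta\in\ft$ at once, rational or not. We show that on invariant spinors $D_\beta$ becomes invertible as $\beta\to\infty$, uniformly in the direction. The family then has an index in Atiyah's $KR$-theory of $\ft$, with the involution $\beta\mapsto-\beta$, and restriction to $\beta=0$ is multiplication by $\eta^k$. A related use of $KR$-theory, for fields of tangent frames, appears in work of Atiyah and Dupont \cite{AD}.

Section \ref{s:background} recalls the real index theory that we need, and Section \ref{s:transverse} sets up the operators and their weight decompositions. The uniform estimate is proved in Section \ref{s:localization}, and the divisibility theorem and its corollaries in Section \ref{s:main}. Section \ref{s:examples} contains the examples, including the spheres of Theorem \ref{t:intro}(3). These rest on a surgery calculation given in Appendix \ref{s:appendix}.

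\section{Background on real index theory}\label{s:background}
In this section we fix conventions and record a criterion for an index to be divisible by a power of $\eta$. General references are \cite{LM,Kasparov,Schroder}.

\subsection{Cycles and indices}
Let $\Cl_q$ be the real Clifford algebra of $\bR^q$, with $v^2=-|v|^2$, and let $A$ be a separable unital real $C^*$-algebra. By a \emph{cycle of degree $q$ over $A$} we mean a pair $(H,D)$ consisting of:
\begin{enumerate}
\item a countably generated $\bZ_2$-graded Hilbert $A$-module $H$ with an action of $\Cl_q$, in which vectors act as odd skew-adjoint operators;
\item an odd regular self-adjoint operator $D$ on $H$ that commutes with $\Cl_q$, such that $(1+D^2)^{-1}$ is compact.
\end{enumerate}
The bounded transform $D(1+D^2)^{-1/2}$ defines a Kasparov module, and hence a class $\ind(H,D)\in KO_q(A)$ \cite{BaajJulg,Kasparov}. The index is additive under direct sums. It does not change if one adds to $D$ a bounded odd self-adjoint operator commuting with $\Cl_q$, and it vanishes if $D^2\ge 1$. The groups $KO_*(A)$ form a module over $KO_*=KO_*(\bR)$, and the cycle $(\Cl_k,0)$ has index $\eta^k$. For $A=\bR$ the theory reduces to that of $\Cl_q$-linear Fredholm operators on real Hilbert spaces.

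\subsection{Real Bott periodicity}
Let $\ft$ be a Euclidean vector space of dimension $k$. Consider the real $C^*$-algebra
\[ \cS_\ft=\{f\in C_0(\ft,\bC)\mid f(-\beta)=\ol{f(\beta)}\}, \]
and let $\ev\colon \cS_\ft\to\bR$ be evaluation at $0$.

\begin{lemma}\label{l:bott}
The image of $\ev_*\colon KO_q(A\otimes \cS_\ft)\to KO_q(A)$ is contained in $\eta^k\cdot KO_{q-k}(A)$.
\end{lemma}
\begin{proof}
A basis of $\ft$ identifies $\cS_\ft$ with $\cS_\bR^{\otimes k}$, so by induction we may take $\ft=\bR$. The real Bott periodicity theorem (\cite{AtiyahKR}; for $C^*$-algebras see \cite{Kasparov,Schroder}) provides a class $\theta\in KO_1(\cS_\bR)$ such that $x\mapsto x\times\theta$ is an isomorphism $KO_{q-1}(A)\to KO_q(A\otimes\cS_\bR)$. Now $\ev_*(x\times\theta)=x\cdot\ev_*\theta$, and $\ev_*\theta\in KO_1=\{0,\eta\}$.
\end{proof}

\begin{proposition}\label{p:criterion}
Let $(H,D)$ be a cycle of degree $q$ over $A$. Let $\beta\mapsto K(\beta)$ be a linear map from $\ft$ to the bounded odd skew-adjoint operators on $H$ that commute with $\Cl_q$. Put $D_\beta=D+\ii K(\beta)$, acting on $H_\bC=H\otimes \bC$. Suppose there are constants $\delta,C>0$ such that $D_\beta^2\ge \delta|\beta|-C$ for all $\beta\in \ft$. Then
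\[ \ind(H,D)\in\eta^k\cdot KO_{q-k}(A). \]
\end{proposition}
\begin{proof}
Let $F_\beta=D_\beta(1+D_\beta^2)^{-1/2}$. Since $D_\beta$ is a bounded perturbation of $D$ depending linearly on $\beta$, the map $\beta\mapsto F_\beta$ is norm continuous, and $1-F_\beta^2=(1+D_\beta^2)^{-1}$ is compact. By hypothesis the norm of $1-F_\beta^2$ tends to $0$ as $\beta\to\infty$. Complex conjugation on $H_\bC$ intertwines $F_\beta$ and $F_{-\beta}$. Therefore the family defines an odd self-adjoint operator $F$, commuting with $\Cl_q$, on the Hilbert $A\otimes\cS_\ft$-module
\[ H\otimes\cS_\ft=\{\psi\in C_0(\ft,H_\bC)\mid \psi(-\beta)=\ol{\psi(\beta)}\}, \]
and $1-F^2$ is compact. The class of $F$ in $KO_q(A\otimes \cS_\ft)$ is sent by $\ev_*$ to the class of $F_0$, which is $\ind(H,D)$. The result follows from Lemma \ref{l:bott}.
\end{proof}

\section{Transverse Dirac operators}\label{s:transverse}
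In this section we describe two settings in which an abelian Lie algebra acts on a cycle, and we decompose the cycle into weight spaces. For the terminology of Riemannian foliations see \cite{Molino} or \cite[Section 2]{LLSS}. The proof of Theorem \ref{t:intro} uses only the first setting, with the foliation by points. In that case $D$ is the usual Clifford-linear Dirac operator.

\subsection{Riemannian foliations}\label{s:setting1}
Let $\fol$ be a Riemannian foliation of codimension $q\ge 1$ on a closed connected manifold $M$, with a transverse spin structure. We assume that $\fol$ is \emph{taut}, and we fix a bundle-like metric for which the leaves are minimal. Integrals are taken with respect to its Riemannian density. For a transverse vector field $Y$, let $\dv Y$ be the trace of $\nabla Y$, where $\nabla$ is the transverse Levi-Civita connection. The Riemannian divergence of the horizontal lift of $Y$ differs from $\dv Y$ by a mean curvature term, which vanishes here. Thus
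\begin{equation}\label{e:div}
\int_M\dv Y=0.
\end{equation}

Let $S$ be the bundle associated to the transverse spin structure and the left action of $\mathrm{Spin}_q$ on $\Cl_q$. It is $\bZ_2$-graded, and it carries a Clifford action $c$ of the normal bundle and a commuting right action of $\Cl_q$. By a \emph{spinor} we mean a smooth $\fol$-invariant section of $S$ or of its complexification. The transverse Dirac operator $D=\sum c(e_i)\nabla_{e_i}$ acts on spinors, and it is symmetric by \eqref{e:div}. Let $H$ be the $L^2$-completion of the space of real spinors.

Spinors can be identified with the $O_q$-invariant sections of a vector bundle over the compact Molino manifold, and $D$ with the restriction of an $O_q$-transversely elliptic operator (cf. \cite[Sections 2 and 3]{LLSS}). We need only the following consequence \cite{Kacimi,GK}: $H$ has an orthonormal basis of smooth eigenspinors of $D$, and the eigenvalues have finite multiplicity and do not accumulate. Hence $(H,D)$ is a cycle of degree $q$ over $A=\bR$. We denote its index by $\alpha(M/\fol)\in KO_q$. For the foliation by points this is $\alpha(M)$.

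Finally, let $\ft$ be an abelian Lie algebra of finite dimension, and let $a$ be an \emph{injective} homomorphism from $\ft$ to the Lie algebra of transverse Killing fields.

\subsection{The Rosenberg index}\label{s:setting2}
Let $M$ be a closed connected Riemannian spin manifold of dimension $q$, foliated by points, with fundamental group $\pi$ and universal cover $\widetilde M$. Let $A=C^*\pi$ be the maximal real group $C^*$-algebra. Twist $S$ and $D$ by the flat bundle $\widetilde M\times_\pi A$. Spinors now have $A$-valued inner products, and their completion $H$ is a Hilbert $A$-module. The pair $(H,D)$ is a cycle \cite{MF}, and its index
\[ \alpha_\pi(M)\in KO_q(C^*\pi) \]
is the \emph{Rosenberg index}. It vanishes if $M$ admits positive scalar curvature \cite{Rosenberg}.

In this setting we assume that a torus $T$ acts isometrically on $M$ with finite kernel, and that the action lifts both to the spin structure and to $\widetilde M$. The lift to $\widetilde M$ commutes with $\pi$, because $T$ is connected. Hence $T$ acts on $\widetilde M\times_\pi A$, and it does so by parallel transport along the orbits. We let $\ft$ be the Lie algebra of $T$, and $a$ the infinitesimal action, which is injective.

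\subsection{Weight spaces}
From now on we work in either of the two settings, and we fix an inner product on $\ft$. We write $|\psi|^2$ for the pointwise inner product of a spinor with itself, and $\pair{\psi}{\psi}=\int_M|\psi|^2$. In the second setting these are positive elements of $A\otimes\bC$, and inequalities between them refer to the order of this $C^*$-algebra.

For $\beta\in\ft$ and $X=a(\beta)$, the Lie derivative on spinors is given by Kosmann's formula (cf. \cite{BG}):
\begin{equation}\label{e:kosmann}
\mathcal{L}_X=\nabla_X-\tfrac14c(\dd X^\flat).
\end{equation}
Here $c(e^i\wedge e^j)=c(e_i)c(e_j)$ for $i\ne j$. The operators $\mathcal L_X$ are even and skew-symmetric. They commute with $D$, with $\Cl_q$, with each other, and with $c(a(\beta'))$ for all $\beta'\in\ft$.

A complex spinor $\psi$ has \emph{weight} $\lambda\in\ft^*$ if $\mathcal L_{a(\beta)}\psi=\ii\lambda(\beta)\psi$ for all $\beta\in\ft$. Let $H_\lambda\subset H_\bC$ be the closure of the space of spinors of weight $\lambda$. It is preserved by $\Cl_q$ and by the operators $c(a(\beta))$. Complex conjugation exchanges $H_\lambda$ and $H_{-\lambda}$.

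\begin{lemma}\label{l:weights}
The module $H_\bC$ is the orthogonal direct sum of the $H_\lambda$. The operator $D$ is the direct sum of its restrictions to the $H_\lambda$, and the spinors of weight $\lambda$ form a core for the restriction to $H_\lambda$.
\end{lemma}
\begin{proof}
In the first setting, the commuting skew-symmetric operators $\mathcal L_X$ preserve the finite dimensional eigenspaces of $D$. So $H_\bC$ has an orthonormal basis of eigenspinors each of which has a weight. In the second setting, $T$ acts unitarily and strongly continuously on $H_\bC$ and commutes with $D$. Averaging against the characters of $T$ gives orthogonal projections onto the $H_\lambda$. These commute with $D$ and preserve smoothness, and their ranges span a dense submodule by Fej\'er's theorem.
\end{proof}

Consequently there is an orthogonal decomposition of real cycles
\begin{equation}\label{e:split}
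(H,D)=(H^\ft,D)\oplus(H',D),\qquad H^\ft\otimes\bC=H_0,\quad H'\otimes\bC=\bigoplus_{\lambda\ne0}H_\lambda.
\end{equation}

\section{Localization}\label{s:localization}
In this section we deform $D$ by constant taming maps, in the terminology of \cite[Section 4]{LLSS}. For $\beta\in\ft$ let
\[ D_\beta=D+\ii\,c(a(\beta)). \]
This operator is self-adjoint and preserves each $H_\lambda$. As $\beta$ grows in a fixed direction, the low eigenspinors localize near the zero set of $a(\beta)$. That set jumps as the direction varies, so we give an estimate that makes no reference to it.

\subsection{Two preliminary formulas}
\begin{lemma}\label{l:square}
Let $X=a(\beta)$, and let $\psi$ be a spinor of weight $\lambda$. Then
\[ \pair{D_\beta\psi}{D_\beta\psi}=\int_M|\nabla\psi|^2+\Big\langle\psi,\Big(|X|^2+\tfrac{\ii}{2}c(\dd X^\flat)+2\lambda(\beta)+\tfrac14\scal\Big)\psi\Big\rangle, \]
where $\scal$ is the transverse scalar curvature.
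\end{lemma}
\begin{proof}
Since $\dv X=0$, the Leibniz rule and \eqref{e:kosmann} give
\[ Dc(X)+c(X)D=c(\dd X^\flat)-2\nabla_X=\tfrac12c(\dd X^\flat)-2\mathcal L_X. \]
Therefore
\[ D_\beta^2=D^2+|X|^2+\tfrac{\ii}{2}c(\dd X^\flat)-2\ii\mathcal L_X. \]
The last term acts on $\psi$ as $2\lambda(\beta)$. Now apply the Lichnerowicz formula $D^2=-\tr\nabla^2+\frac14\scal$ on local transversals, and integrate by parts using \eqref{e:div}.
\end{proof}

The second formula is a version of the uncertainty principle. Inequalities of this type are familiar in the study of Schr\"odinger operators, cf. \cite{HM}.

\begin{lemma}\label{l:uncertainty}
For every transverse vector field $Y$ and every spinor $\psi$,
\[ \int_M|\nabla\psi|^2\ge\int_M\big(\dv Y-|Y|^2\big)|\psi|^2. \]
\end{lemma}
\begin{proof}
We have
\[ 0\le|\nabla\psi+Y^\flat\otimes\psi|^2=|\nabla\psi|^2+|Y|^2|\psi|^2+Y\big(|\psi|^2\big). \]
By \eqref{e:div} the last term has the same integral as $-(\dv Y)|\psi|^2$.
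\end{proof}

\subsection{A uniform estimate}
\begin{theorem}\label{t:estimate}
There are constants $\delta,C>0$ such that, for all $\beta\in\ft$ and $\lambda\in\ft^*$,
\[ D_\beta^2\ge\delta|\beta|+2\lambda(\beta)-C\qquad\text{on }H_\lambda. \]
\end{theorem}
\begin{proof}
We may assume $\ft\ne0$. Write $\beta=s\beta_0$ with $s\ge0$ and $|\beta_0|=1$, and put $X=a(\beta_0)$. Let $R=\nabla X$, a skew-adjoint endomorphism of the normal bundle, and let $|R|=(R^*R)^{1/2}$.

A Killing field is determined locally by its $1$-jet at a point. So the set where $X$ and $R$ both vanish is open and closed. It is empty, because $M$ is connected and $a$ is injective. By compactness of $M$ and of the unit sphere in $\ft$, there is $\delta>0$ such that
\begin{equation}\label{e:jet}
\tfrac14\tr|R|+|X|\ge2\delta
\end{equation}
at every point of $M$ and for every $\beta_0$.

At a given point, choose an orthonormal frame in which $R$ is a sum of rotation blocks with speeds $w_j\ge0$ (and a zero block of size one if $q$ is odd). Then $\dd X^\flat=2\sum_jw_j\,e^{2j-1}\wedge e^{2j}$ and $\tr|R|=2\sum_jw_j$. It follows that
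\begin{equation}\label{e:spinterm}
\tfrac{\ii}{2}c(\dd X^\flat)\ge-\tfrac12\tr|R|.
\end{equation}

Set $\epsilon=\delta/q$ and
\[ J=R^*(R^*R+\epsilon^2)^{-1/2}. \]
This is an $\fol$-invariant endomorphism of the normal bundle, of norm at most $1$. It depends smoothly on the point of $M$ and on $\beta_0$. If $\sigma$ runs over the $q$ singular values of $R$, then
\[ \tr(JR)=\sum_\sigma\frac{\sigma^2}{(\sigma^2+\epsilon^2)^{1/2}}\ge\sum_\sigma(\sigma-\epsilon)=\tr|R|-\delta. \]
Hence there is a constant $C_1>0$, independent of $\beta_0$, such that
\[ \dv(JX)=\tr(JR)+\sum_ig\big((\nabla_{e_i}J)X,e_i\big)\ge\tr|R|-\delta-C_1|X|. \]
Apply Lemma \ref{l:uncertainty} to $Y=\frac34sJX$. Since $|JX|\le|X|$, we obtain
\begin{equation}\label{e:kinetic}
\int_M|\nabla\psi|^2\ge\int_M\Big(\tfrac34s\tr|R|-s\delta-C_1s|X|-\tfrac9{16}s^2|X|^2\Big)|\psi|^2.
\end{equation}

Let $\psi$ have weight $\lambda$. Substituting \eqref{e:spinterm} and \eqref{e:kinetic} into Lemma \ref{l:square} gives
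\[ \pair{D_\beta\psi}{D_\beta\psi}\ge\int_M\big(V+2\lambda(\beta)\big)|\psi|^2, \]
where
\[ V=s\Big(\tfrac14\tr|R|+|X|-\delta\Big)+\Big(\tfrac7{16}s^2|X|^2-(C_1+1)s|X|\Big)+\tfrac14\scal. \]
By \eqref{e:jet} the first term is at least $s\delta$. The second term is at least $-\frac47(C_1+1)^2$, and the third is bounded. Thus $V\ge s\delta-C$ with $C$ independent of $\beta$ and $\lambda$. The spinors of weight $\lambda$ form a core by Lemma \ref{l:weights}, so the proof is complete.
\end{proof}

\subsection{The non-zero weights}
\begin{corollary}\label{c:nonzero}
In the decomposition \eqref{e:split}, $\ind(H',D)=0$.
\end{corollary}
\begin{proof}
For $\lambda\ne0$ let $\beta_\lambda\in\ft$ be the unit vector with $\lambda(\beta_\lambda)=|\lambda|$. Let $B$ be the operator on $H'\otimes\bC$ that acts on $H_\lambda$ as $\ii\,c(a(\beta_\lambda))$. It is bounded, odd and self-adjoint, and it commutes with $\Cl_q$. Since $\beta_{-\lambda}=-\beta_\lambda$, it also commutes with complex conjugation. So $B$ is the complexification of an operator on $H'$, and $\ind(H',D)=\ind(H',D+sB)$ for all real $s$. On $H_\lambda$ we have $D+sB=D_{s\beta_\lambda}$. Take $s=(C+1)/\delta$. Then Theorem \ref{t:estimate} gives $(D+sB)^2\ge1$ on every $H_\lambda$ with $\lambda\ne 0$, and the index vanishes.
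\end{proof}

\section{Divisibility of the index}\label{s:main}
In this section we prove the divisibility theorem and derive its consequences for the degree of symmetry and for scalar curvature.

\subsection{The main theorem}
\begin{theorem}\label{t:main}
In the setting of Section \ref{s:setting1} or of Section \ref{s:setting2}, let $k=\dim\ft$. Then
\[ \ind(H,D)\in\eta^k\cdot KO_{q-k}(A). \]
In particular the index has order at most $2$ if $k\ge1$, and it vanishes if $k\ge3$.
\end{theorem}
\begin{proof}
By \eqref{e:split} and Corollary \ref{c:nonzero}, $\ind(H,D)=\ind(H^\ft,D)$. The operators $K(\beta)=c(a(\beta))$ on $H^\ft$ are bounded, odd and skew-adjoint. They commute with $\Cl_q$ and depend linearly on $\beta$. Theorem \ref{t:estimate} with $\lambda=0$ is exactly the remaining hypothesis of Proposition \ref{p:criterion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:intro}, parts (1) and (2)]
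For (1), choose an invariant metric and apply Theorem \ref{t:main} in the setting of Section \ref{s:setting1}, with the foliation by points.

For (2), let a compact connected group $G$ act effectively on $M$. If $G$ were non-abelian, then $M$ would admit positive scalar curvature by the theorem of Lawson and Yau \cite{LY}, and $\alpha(M)$ would vanish \cite{Hitchin}. So $G$ is a torus. If $\dim G>k$, then $G$ contains a torus of dimension $k+1$, and (1) gives $\alpha(M)\in\eta^{k+1}\cdot KO_{8j-1}=0$, a contradiction.
\end{proof}

Part (3) is proved in Section \ref{s:spheres}.

\begin{remark}
If a torus action on $M$ does not lift to the spin structure, then $H_0=0$. In that case Corollary \ref{c:nonzero} alone gives $\alpha(M)=0$, which is the theorem of Ono \cite{Ono}.
\end{remark}

\begin{corollary}
Let $j\ge1$ and $k\in\{1,2\}$. Every closed connected spin manifold of dimension $8j+k$ is homeomorphic to a smooth manifold whose degree of symmetry is at most $k$.
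\end{corollary}
\begin{proof}
Let $\Sigma$ be a Hitchin sphere of the same dimension. The manifolds $M$ and $M\#\Sigma$ are homeomorphic, and one of them has $\alpha\ne0$.
\end{proof}

\subsection{Positive scalar curvature}
\begin{proof}[Proof of Corollary \ref{c:intro}]
A closed simply connected manifold of dimension at least $5$ admits positive scalar curvature if it is not spin \cite{GromovLawson}, or if it is spin and $\alpha(M)=0$ \cite{Stolz}. Suppose $M$ is spin and $N(M)\ge3$. Then $M$ carries an effective action either of a non-abelian compact connected group or of a $3$-torus. In both cases $\alpha(M)=0$, by \cite{LY} and Theorem \ref{t:intro}(1) respectively. The spheres of dimension $8j+2$ in Theorem \ref{t:intro}(3) have $N=2$ and admit no such metric.
\end{proof}

The same argument shows that $N(M)\ge2$ suffices unless $n\equiv2\bmod 8$. We make no claim that the metric can be chosen invariant.

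\subsection{The fundamental group}
For an action of a torus $T$ on a connected manifold $M$, an orbit map induces a homomorphism $\pi_1(T)\to\pi=\pi_1(M)$ whose image is central.

\begin{theorem}\label{t:rosenberg}
Let a torus $T$ act effectively on a closed connected spin manifold $M$ of dimension $n$. Let $k$ be the rank of the kernel of $\pi_1(T)\to\pi$. Then
\[ \alpha_\pi(M)\in\eta^k\cdot KO_{n-k}(C^*\pi). \]
In particular $\alpha_\pi(M)=0$ if a $3$-torus acts effectively on $M$ with a fixed point.
\end{theorem}
\begin{proof}
Identify $\pi_1(T)$ with a lattice in the Lie algebra of $T$. Let $\Lambda$ be the kernel of $\pi_1(T)\to\pi$, and let $\ft$ be its real span. The action of the vector group $\ft$ on $M$ lifts to $\widetilde M$ and to the spin structure. The subgroup $\Lambda$ acts trivially on $\widetilde M$, since the corresponding orbits are null-homotopic loops. It acts on the spin structure through a homomorphism $\Lambda\to\{\pm1\}$. Thus the torus $\ft/2\Lambda$ satisfies the assumptions of Section \ref{s:setting2}, and Theorem \ref{t:main} applies. If there is a fixed point, then $\Lambda=\pi_1(T)$.
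\end{proof}

\begin{corollary}\label{c:center}
Let $M$ be a closed connected spin manifold with $\alpha_\pi(M)\ne0$, and let $r$ be the torsion-free rank of the center of $\pi$. Then $N(M)\le r+2$. If $2\alpha_\pi(M)\ne0$, then $N(M)\le r$.
\end{corollary}
\begin{proof}
By \cite{LY,Rosenberg}, a compact connected group acting effectively on $M$ is a torus $T$. The kernel of $\pi_1(T)\to\pi$ has rank at least $\dim T-r$. Now use Theorem \ref{t:rosenberg} and $2\eta=\eta^3=0$.
\end{proof}

\section{Examples}\label{s:examples}
In this section we show that the bounds above are attained, and we give applications to Killing foliations and K-contact manifolds.

\subsection{Free actions}
Let $P\to Q$ be a principal $T^k$-bundle over a closed connected spin manifold. A connection identifies $TP$ with the direct sum of the pullback of $TQ$ and the trivial bundle with fiber $\ft$. This equips $P$ with the \emph{pullback spin structure}, to which the action lifts. Conversely, every spin structure on $P$ to which the action lifts is pulled back from $Q$. The following formula is well known.

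\begin{lemma}\label{l:free}
For the pullback spin structure, $\alpha(P)=\eta^k\cdot\alpha(Q)$.
\end{lemma}
\begin{proof}
Give $P$ a connection metric with a fixed invariant metric on the fibers. The invariant spinors on $P$ are the sections of $S_Q\widehat\otimes\Cl_k$. On these, the Dirac operator of $P$ differs from $D_Q\widehat\otimes1$ by an operator of order zero. Therefore $\ind(H^\ft,D)=\alpha(Q)\cdot\ind(\Cl_k,0)=\alpha(Q)\cdot\eta^k$. The other weights do not contribute, by Corollary \ref{c:nonzero}.
\end{proof}

\subsection{Homotopy spheres}\label{s:spheres}
We alter a linear action by changing the smooth structure on part of its orbit space. This is a classical way to produce exotic actions, cf. \cite{BP,SchultzCircle}.

\begin{proof}[Proof of Theorem \ref{t:intro}(3)]
Put $m=8j-6$ and $Y=D^m\times\CP^3$. Let $\Sigma_0$ be the unit sphere, of dimension $8j+k$, in the following representation of $T^k$:
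\begin{itemize}
\item for $k=1$, the space $\bR^m\oplus\bC^4$, with weights $1,1,1,1$ on $\bC^4$;
\item for $k=2$, the space $\bR^{m-1}\oplus\bC^4\oplus\bC$, with weights $(1,1),(1,0),(1,0),(1,0)$ on $\bC^4$ and weight $(0,1)$ on $\bC$.
\end{itemize}
The real summand is acted on trivially. In both cases the sum of the weights is divisible by $2$, so the action lifts to the spin structure of $\Sigma_0$.

Consider the open set where the $\bC^4$-component is non-zero and, if $k=2$, the $\bC$-component is non-zero as well. The action on this set is free, and the quotient is diffeomorphic to $\bR^m\times\CP^3$. (For $k=2$, first use the second circle to make the last coordinate real and positive.) Let $P_Y\subset\Sigma_0$ be the part lying over $Y$, and let $W$ be the closure of its complement. The spin structure of $\Sigma_0$ restricts on $P_Y$ to the pullback of the unique spin structure of $Y$.

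Proposition \ref{p:smoothing} provides a homotopy equivalence $f\colon Q\to Y$, which is a diffeomorphism on the boundary, such that the closed spin manifold $\ol Q=Q\cup_\partial(-Y)$ has odd $\Ah$-genus. Let $P_Q=f^*P_Y$ and
\[ \Sigma=W\cup_\partial P_Q. \]
The torus $T^k$ acts smoothly and effectively on $\Sigma$. The identity of $W$ and the bundle map $P_Q\to P_Y$ glue to a homotopy equivalence $\Sigma\to\Sigma_0$, so $\Sigma$ is a homotopy sphere.

Give the principal bundle $\ol P=P_Q\cup_\partial(-P_Y)$ over $\ol Q$ the pullback spin structure. On $P_Y$ it agrees with the spin structure coming from $\Sigma_0$. Thus $-W$, $P_Y$ and $P_Q$ are spin manifolds with the same spin boundary, and cutting and pasting gives $[\Sigma]-[\Sigma_0]=[\ol P]$ in spin bordism. By Lemma \ref{l:free},
\[ \alpha(\Sigma)=\alpha(\ol P)=\eta^k\cdot\alpha(\ol Q). \]
This is non-zero, because $\alpha(\ol Q)$ is an odd multiple of the generator of $KO_{8j}$. Finally $N(\Sigma)\ge k$ by construction, and $N(\Sigma)\le k$ by part (2).
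\end{proof}

For $k=2$, the product $\Sigma\times T^r$ has non-zero Rosenberg index and carries an effective action of $T^{r+2}$. So the first bound in Corollary \ref{c:center} is attained as well. We do not determine which individual Hitchin spheres have the maximal degree of symmetry.

\subsection{Killing foliations and suspensions}
A Riemannian foliation is a \emph{Killing foliation} if its Molino sheaf is globally constant. The global sections then form an abelian Lie algebra of transverse Killing fields \cite{Molino}, which is zero exactly when all leaves are closed. A transversely oriented Killing foliation of a closed oriented manifold has non-zero basic cohomology in the top degree \cite{Sergiescu}, and so it is taut \cite{Masa}. Theorem \ref{t:main} therefore gives the following.

\begin{corollary}\label{c:killing}
Let $\fol$ be a Killing foliation of codimension $q$ on a closed connected oriented manifold $M$, with a transverse spin structure. Let $k$ be the dimension of its structural Lie algebra. Then $\alpha(M/\fol)\in\eta^k\cdot KO_{q-k}$.
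\end{corollary}

Gorokhovsky and Lott \cite[Corollary 1]{GL} proved that the integer index vanishes for $k>0$, assuming that the isotropy groups of the closure of the holonomy groupoid are connected. The next example shows that the mod 2 index can survive for $k=1,2$.

\begin{example}
Let $\Sigma$ be one of the spheres of Section \ref{s:spheres}, with an invariant metric. The action of $T^k$ lifts to the spin structure, since it does so over $W$. Choose $t\in T^k$ generating a dense subgroup, and let $\fol$ be the suspension flow on the mapping torus $M$ of $t$. This is a Killing foliation with structural Lie algebra $\bR^k$. Its spinors are the $T^k$-invariant spinors on $\Sigma$. By Corollary \ref{c:nonzero}, $\alpha(M/\fol)=\alpha(\Sigma)\ne0$.
\end{example}

\subsection{K-contact manifolds}
The Reeb field of a closed connected K-contact manifold is Killing, so the closure of its flow is a torus. The structure is called \emph{irregular} if this torus has dimension at least $2$. A contact manifold has odd dimension, and $\eta^2\cdot KO_{n-2}=0$ for odd $n$. Hence Theorem \ref{t:intro}(1), together with \cite{GromovLawson,Stolz}, implies the following.

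\begin{corollary}
A closed connected spin manifold with an irregular K-contact structure has $\alpha=0$. A closed simply connected manifold of dimension at least $5$ with an irregular K-contact structure admits positive scalar curvature.
\end{corollary}

\appendix
\section{A homotopy smoothing of \texorpdfstring{$D^m\times\CP^3$}{Dm x CP3}}\label{s:appendix}
In this appendix we construct the manifold $Q$ used in Section \ref{s:spheres}. We rely on two standard theorems.
\begin{enumerate}
\item[(a)] The Adams conjecture \cite{Quillen}: if $Z$ is a finite complex and $\gamma\in\widetilde{KO}(Z)$, then $3^e(\psi^3-1)\gamma$ is stably fiber homotopy trivial for large $e$.
\item[(b)] Simply connected surgery \cite{Browder}: let $Y$ be a compact simply connected manifold of dimension $4l\ge8$, and let $\xi\in\widetilde{KO}(Y/\partial Y)$ be stably fiber homotopy trivial. Then there is a degree one normal map $f\colon Q\to Y$, which is a diffeomorphism on the boundary, with $TQ\cong f^*(TY\oplus\xi)$ stably and relative to the boundary. If $\sign(Q)=\sign(Y)$, then $f$ can be made a homotopy equivalence by surgeries in the interior of $Q$.
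\end{enumerate}

\begin{proposition}\label{p:smoothing}
Let $j\ge1$, $m=8j-6$ and $Y=D^m\times\CP^3$. There is a compact smooth manifold $Q$ and a homotopy equivalence $f\colon Q\to Y$, which is a diffeomorphism on the boundary, such that $\ol Q=Q\cup_\partial(-Y)$ is spin and has odd $\Ah$-genus.
\end{proposition}
\begin{proof}
Let $Z=Y/\partial Y=S^m\wedge\CP^3_+$. Its reduced cohomology has the basis $u,ux,ux^2,ux^3$, where $u$ has degree $m$ and $x$ has degree $2$. All products vanish, since $Z$ is a suspension. The basis elements of degree divisible by $4$ are $ux$, of degree $4(2j-1)$, and $ux^3$, of degree $8j$.

Let $\xi\in\widetilde{KO}(Z)$, and write $\ph_i(\xi)$ for the component of degree $4i$ of $\mathrm{ch}(\xi\otimes\bC)$. Let $B_{2i}$ be the Bernoulli numbers. We have the expansions
\[ \log\frac{z/2}{\sinh(z/2)}=-\sum_{i\ge1}\frac{B_{2i}\,z^{2i}}{2i\,(2i)!},\qquad \log\frac{z}{\tanh z}=\sum_{i\ge1}2^{2i+1}(2^{2i-1}-1)\frac{B_{2i}\,z^{2i}}{2i\,(2i)!}. \]
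As products vanish, they yield
\begin{equation}\label{e:classes}
\Ah_i(\xi)=-\frac{B_{2i}}{4i}\ph_i(\xi),\qquad L_i(\xi)=-2^{2i+1}(2^{2i-1}-1)\Ah_i(\xi).
\end{equation}
Write $\Ah(\xi)=1+a\,ux+b\,ux^3$ with $a,b\in\mathbb Q$.

Suppose that $\xi$ is stably fiber homotopy trivial, and let $Q\to Y$ be the normal map of (b). Then $\ol Q$ maps with degree one to $S^m\times\CP^3$, and its stable tangent bundle is pulled back from $T(S^m\times\CP^3)\oplus\xi$. Since $\Ah(\CP^3)=1-\frac16x^2$ and $L(\CP^3)=1+\frac43x^2$, we obtain
\begin{align}
\Ah(\ol Q)&=b-\tfrac16a,\label{e:Ahat}\\
\sign(\ol Q)&=-2^{4j+1}\Big((2^{4j-1}-1)\,b+\tfrac13(2^{4j-3}-1)\,a\Big).\label{e:sign}
\end{align}

We now choose $\xi$. Let $\tau\in\widetilde K(S^m)$ be the generator with $\mathrm{ch}(\tau)=u$, and let $\mathcal O(1)$ be the hyperplane bundle on $\CP^3$. Let $\gamma_1$ be the real class underlying $\tau\cdot(\mathcal O(1)-1)$. Because $m/2$ is odd, the conjugate of $\tau$ is $-\tau$, and so
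\[ \ph(\gamma_1)=u(e^x-e^{-x})=2ux+\tfrac13ux^3. \]
Let $\gamma_2$ be the pullback of a generator of $\widetilde{KO}(S^{8j})$ under the collapse map onto the top cell. Complexification is an isomorphism for $S^{8j}$, so we may arrange that $\ph(\gamma_2)=ux^3$. For integers $p,r$ put
\[ \xi=3^e(\psi^3-1)(p\gamma_1+r\gamma_2), \]
with $e$ as in (a). The operation $\psi^3$ multiplies $\ph_i$ by $3^{2i}$. Hence \eqref{e:classes} gives
\[ a=3^e\cdot2p\,\epsilon_{2j-1},\qquad b=3^e\Big(\frac p3+r\Big)\epsilon_{2j},\qquad\text{where }\epsilon_i=-(3^{2i}-1)\frac{B_{2i}}{4i}. \]

Let $v$ denote the $2$-adic valuation. We have $v(3^{2i}-1)=v(i)+3$, and $v(B_{2i})=-1$ by the von Staudt--Clausen theorem. Thus $v(\epsilon_i)=0$. The expression \eqref{e:sign} vanishes if
\[ \frac rp=-\frac13-\frac{2\,(2^{4j-3}-1)\,\epsilon_{2j-1}}{3\,(2^{4j-1}-1)\,\epsilon_{2j}}. \]
The right hand side is a rational number with odd denominator, so there is a solution in integers with $p$ odd. (For $j=1$ one can take $p=21$ and $r=-5$.) For this solution $v(a)=1$, and the vanishing of \eqref{e:sign} forces $v(b)=1$. By \eqref{e:Ahat}, $\Ah(\ol Q)$ has valuation $0$.

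By Novikov additivity, $\sign(Q)-\sign(Y)=\sign(\ol Q)=0$. So by (b) we may assume that $f$ is a homotopy equivalence; the surgeries do not change the Pontryagin numbers of $\ol Q$. Then $\ol Q$ is homotopy equivalent to $S^m\times\CP^3$. It is therefore spin, and $\Ah(\ol Q)$ is an odd integer.
\end{proof}

\end{document}
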